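\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cX}{\mathcal X}
\newcommand{\tX}{\widetilde X}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title{Deformation rigidity for negatively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the complex structure of a compact K\"ahler manifold of dimension at least two with negative sectional curvature cannot be deformed. This settles the deformation form of Yau's rigidity conjecture in every dimension. More generally, an algebraic family of canonically polarized manifolds with a nonpositively curved K\"ahler fiber is isotrivial if its outer monodromy is finite. A Bochner formula and a Schwarz type lemma show that a certain intersection number is positive for a nontrivial family. A Hessian comparison theorem and Floer homology show that it vanishes.
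\end{abstract}

\section*{Introduction}

Calabi and Vesentini \cite{CV} proved that compact quotients of irreducible bounded symmetric domains of dimension at least two have no deformations. In the 1970s Yau conjectured that negative curvature alone forces rigidity: a compact K\"ahler manifold of dimension $n\ge2$ with negative sectional curvature should carry only one complex structure, up to conjugation (see the introduction of \cite{CY}). Siu \cite{Si} proved rigidity among K\"ahler manifolds when the curvature is strongly negative, and Zheng \cite{Zh} treated surfaces. Chen and Yang \cite{CY} showed that every compact K\"ahler manifold homotopy equivalent to a negatively curved one has ample canonical bundle. For $n\geq3$ the sectional curvature does not control the curvature term in Siu's Bochner formula. To our knowledge it was not known in these dimensions whether the complex structure can vary in a family.

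We show that it cannot. \emph{If $X$ is a compact K\"ahler manifold of dimension $n\ge2$ with negative sectional curvature, then all small deformations of $X$, and all fibers of any connected family of K\"ahler manifolds containing $X$, are biholomorphic to $X$} (Theorem \ref{rigid}). This follows from an isotriviality theorem which only requires nonpositive curvature (Theorem \ref{iso}). We do not prove the strong form of the conjecture, which also concerns complex structures in other deformation classes.

A nontrivial deformation would produce a stable family $Y$ over a compact curve $B$, and we compute $K_{Y/B}^{n+1}$ in two ways. The analytic estimates follow a scheme which goes back to Ahlfors and Yau, and which also appears in the Schwarz type lemmas of Dong, Ren and Yu \cite{DRY}: a Bochner formula is combined with a localized maximum principle, and the distance function of an auxiliary Riemannian metric is controlled by a comparison theorem. In \S\ref{s2} the first two ingredients give $K_{Y/B}^{n+1}>0$. This inequality is known, and the argument is essentially Schumacher's \cite{Sc}. In \S\ref{s3} the comparison theorem, together with McDuff's method \cite{McD}, places the graphs of the symplectic monodromy maps in $T^*X$. There the theorems of Fukaya--Seidel--Smith, Nadler, Abouzaid and Kragh determine their Floer homology. In \S\ref{s4} we compare this with the fixed points near a singular fiber, and in \S\ref{s5} we conclude that $K_{Y/B}^{n+1}=0$.

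The relation between fixed points of the monodromy and discrepancies is due to McLean \cite{McL}, and was developed by Fern\'andez de Bobadilla and Pe\l ka \cite{FP}. We derive the version needed here from a metric of Poincar\'e type. The energy estimate in Proposition \ref{const} adapts the usual proof that the spectral norm is nondegenerate \cite{Sw}.

\section{Families of canonically polarized manifolds}\label{s1}

Throughout, $(X,g)$ is a compact connected K\"ahler manifold of dimension $n\geq 1$ with nonpositive sectional curvature and ample canonical bundle. Its fundamental group $\Gamma$ acts on the universal cover $\tX$, and every $\gamma\ne1$ has positive translation length $|\gamma|$. The center of $\Gamma$ is trivial. Indeed, a nontrivial central element would be a Clifford translation and would give a nonzero parallel, hence holomorphic, vector field on $X$.

\begin{definition}
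A \emph{family through $X$} is a smooth projective morphism $f:\cX^\circ\to B^\circ$ onto a smooth connected algebraic curve, whose fibers have ample canonical bundle, and whose fiber over a base point is $X$. Its \emph{outer monodromy} is the homomorphism $\pi_1(B^\circ)\to\Out(\Gamma)$. It is \emph{isotrivial} if all its fibers are biholomorphic.
\end{definition}

Until \S\ref{s5} we fix a family through $X$ with finite outer monodromy. Isotriviality means that the map to the moduli space \cite{Vi} is constant. It is therefore unaffected by finite base change, or by deleting finitely many other fibers. So we may assume that $B^\circ$ is affine and the outer monodromy is trivial. Since $\Gamma$ has no center, we then have
\begin{equation}\label{prod}
\pi_1(\cX^\circ)=\Gamma\times\pi_1(B^\circ),\qquad \cX^\circ\simeq X\times B^\circ ,
\end{equation}
where $\simeq$ denotes homotopy equivalence of these aspherical spaces. Let $\rho:\pi_1(\cX^\circ)\to\Gamma$ be the projection. Let $B$ be the smooth completion of $B^\circ$ and $P=B\setminus B^\circ$. We recall stable and semistable reduction.

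\begin{lemma}[\cite{Ko}, \cite{KKMS}]\label{models}
After a further finite base change, the family extends to projective morphisms $\cX\xrightarrow{\pi}Y\to B$ such that
\begin{enumerate}[(i)]
\item $Y$ has canonical singularities and reduced fibers, and $K_{Y/B}$ is ample over $B$;
\item $\cX$ is smooth, and its fibers over $P$ are reduced simple normal crossing divisors;
\item $\pi$ is an isomorphism over $B^\circ$, and there is a divisor $G$ supported over $P$ such that $-G$ is $\pi$-ample.
\end{enumerate}
\end{lemma}

Let $E_j$ be the components of the fibers of $\cX$ over $P$, and let $E_j^\circ=E_j\setminus\bigcup_{k\ne j}E_k$. Let $F$ be the class of a fiber. We write
\begin{equation}\label{disc}
K_{\cX/B}=\pi^*K_{Y/B}+\sum e_jE_j,\qquad G=\sum g_jE_j .
\end{equation}
Here $e_j\ge0$, and $e_j=0$ unless $E_j$ is $\pi$-exceptional.

\begin{lemma}\label{extend}
The homomorphism $\rho$ factors through $\pi_1(\cX)$.
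\end{lemma}

\begin{proof}
We must show that $\rho$ kills the meridians of the $E_j$. Fix $b\in P$ and cut $\cX$ by $n-1$ general very ample divisors. Near $b$ we obtain a semistable family of curves which meets every $E_j$ over $b$. By the Lefschetz theorem, the fundamental group of its general fiber surjects onto $\Gamma$.

Let $M$ be the part of this family over a small circle around $b$. It is glued along tori, one for each node, from pieces $C\times S^1$. Here $C$ is a component of the special curve with discs about the nodes removed, and $S^1$ is a meridian. Each lift $v$ of a piece to the universal cover of $M$ determines a meridian $\mu_v\in\pi_1(M)$, which is central in the stabilizer of $v$. If $w$ is adjacent to $v$, the local equation $t=xy$ shows that the corresponding boundary curve of $C$ is $\mu_w\mu_v^{-1}$. Put $\gamma_v=\rho(\mu_v)$. The boundary of $C$ is null-homologous in $C$. Hence every homomorphism $h$ from the centralizer of $\gamma_v$ to $\mathbb R$ satisfies
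\begin{equation}\label{harm}
\sum_w\big(h(\gamma_w)-h(\gamma_v)\big)=0,
\end{equation}
where one neighbor $w$ is chosen for each node on the component.

The $\gamma_v$ lie in finitely many conjugacy classes. Choose $v$ with $|\gamma_v|$ maximal, and suppose that $\gamma_v\neq1$. The union of the axes of $\gamma_v$ splits as $Q\times\mathbb R$. An element $\delta$ of the centralizer acts on it by an isometry $\delta_Q$ of $Q$ and a translation $h(\delta)$, and $|\delta|^2=|\delta_Q|^2+h(\delta)^2$ (cf. \cite[II.6.8--6.9]{BH}). Thus
\[
h(\gamma_w)\le|\gamma_w|\le|\gamma_v|=h(\gamma_v),
\]
and \eqref{harm} forces equality for all neighbors $w$. Then $\gamma_w\gamma_v^{-1}$ has translation length zero, so $\gamma_w=\gamma_v$. By connectedness all the $\gamma_w$ coincide. Their common value commutes with $\rho(\pi_1(M))=\Gamma$, which is impossible.
\end{proof}

Consequently there is a continuous map $q:\cX\to X$ which induces $\rho$ and is homotopic to the identity on the fiber $X$. Set
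\begin{equation}\label{alpha}
\alpha=q^*c_1(K_X),\qquad\text{so that}\qquad \alpha^{n+1}=0 .
\end{equation}
By Takayama's theorem \cite{Ta}, a resolution of log terminal singularities preserves the fundamental group. So $q$ factors through $Y$ up to homotopy, and $\alpha$ vanishes on all curves contracted by $\pi$. We denote by $\widetilde\cX\to\cX$ the $\Gamma$-covering defined by $\rho$. Its fibers over $B^\circ$ are the universal covers of the fibers of $f$.

\section{A Schwarz type lemma for relative volume elements}\label{s2}

Each smooth fiber $X_t$ has a K\"ahler--Einstein metric $\omega_t$ with $\operatorname{Ric}(\omega_t)=-\omega_t$. The volume elements of these metrics define a smooth metric on $K_{\cX^\circ/B^\circ}$, whose curvature form $\Theta$ restricts to $\omega_t$. Let $\xi$ be the lift of $\partial/\partial t$ which is $\Theta$-orthogonal to the fibers. Put $c=|\xi|^2_\Theta$ and $\nu=\bar\partial\xi|_{X_t}$.

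\begin{lemma}[\cite{Sc}]
On each smooth fiber one has the Bochner formula
\begin{equation}\label{boch}
-\triangle_{\omega_t}c+c=|\nu|^2 .
\end{equation}
\end{lemma}

By the maximum principle $\Theta\ge0$, and $\Theta>0$ along each fiber on which $\nu\not\equiv0$. If $\nu$ vanishes identically, the flows of the real and imaginary parts of $\xi$ identify the fibers biholomorphically.

\begin{lemma}\label{schwarz}
Let $\sqrt{-1}\sum h_{i\bar j}dy^i\wedge d\bar y^j$ be a K\"ahler--Einstein metric with Einstein constant $-1$ on a neighborhood of $\{|y|\le a\}\subset\mathbb C^n$. Then $v=\det(h_{i\bar j})$ satisfies
\[
(a^2-|y|^2)^{2n}v\le(2na^2)^n\qquad (|y|\le a).
\]
\end{lemma}

\begin{proof}
We have $\sum_i(\log v)_{i\bar i}=\sum_i h_{i\bar i}\ge nv^{1/n}$. At a maximum point of $(a^2-|y|^2)^{2n}v$ in the ball, it follows that
\[
nv^{1/n}\le 2n\Big(\frac{n}{a^2-|y|^2}+\frac{|y|^2}{(a^2-|y|^2)^2}\Big)\le\frac{2n^2a^2}{(a^2-|y|^2)^2}.\qedhere
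\]
\end{proof}

\begin{proposition}\label{positive}
If the family is not isotrivial, then $K_{Y/B}^{n+1}>0$.
\end{proposition}

\begin{proof}
Near a point of $E_j^\circ$ there are coordinates $(t,y)$ in which $f=t$. The weight $\log v$ of the above metric is plurisubharmonic for $t\ne0$. By Lemma \ref{schwarz} it is locally bounded above near $t=0$. It therefore extends across $E_j^\circ$, and then across the remaining set, which has codimension two. Thus $K_{\cX/B}$ has a positive curvature current which is smooth and strictly positive on an open set. By \cite{Bo} it is big, and so is $K_{Y/B}$.

For sufficiently divisible $l$, the bundle $f_*\mathcal O(lK_{\cX/B})$ is nef \cite{Ka}. By \eqref{disc} it is also the direct image of $\mathcal O(lK_{Y/B})$, which is relatively generated. Hence $K_{Y/B}$ is nef as well as big, and the assertion follows.
\end{proof}

\section{Hessian comparison and Lagrangian graphs}\label{s3}

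Let $\omega$ be any K\"ahler form on $X$, not necessarily that of $g$. Consider
\[
W=(\tX\times\tX)/\Gamma,\qquad\varpi=\omega\oplus(-\omega),
\]
where $\Gamma$ acts diagonally. The form $\varpi$ is K\"ahler for the complex structure $I=(J,-J)$, and the diagonal $\Delta\cong X$ is Lagrangian. We measure lengths with the auxiliary metric $g\oplus g$, which is uniformly equivalent to the metric of $\varpi$. For this metric $\Delta$ is totally geodesic and its normal exponential map is a diffeomorphism. Let $r$ be the distance from $\Delta$. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

\begin{lemma}\label{hess}
There is a constant $C$ such that $\psi=Cr^2$ satisfies $dd^c\psi\ge\varpi$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a tangent vector at a point of $W$. Along the normal geodesic from $\Delta$ to this point, parametrized by $[0,1]$, let $Z$ be the Jacobi field with $Z(1)=\zeta$ coming from a variation through normal geodesics. Identify tangent spaces by parallel transport, and let $\zeta^\perp$ be the component of $\zeta$ normal to $\Delta$. Since $Z(0)$ is tangent to $\Delta$ and the curvature is nonpositive, the second variation formula gives
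\[
\operatorname{Hess}(r^2/2)(\zeta,\zeta)\ge\int_0^1|Z'|^2\ge|Z(1)-Z(0)|^2\ge|\zeta^\perp|^2 .
\]
Now $I$ is parallel and exchanges the tangent and normal spaces of $\Delta$. So the values of this Hessian on $\zeta$ and on $I\zeta$ add up to at least $|\zeta|^2$.
\end{proof}

\begin{lemma}\label{embed}
The form $\varpi$ has a primitive which vanishes on $\Delta$ and makes $W$ an increasing union of Liouville domains retracting onto $\Delta$. Each of these domains has an exact symplectic embedding into $T^*X$ which identifies $\Delta$ with the zero section.
\end{lemma}

\begin{proof}
The radial contraction onto $\Delta$ does not increase lengths. The homotopy formula therefore gives a primitive $\lambda$ of $\varpi$ with $|\lambda|=O(r)$. Also $|d^c\psi|=O(r)$. The K\"ahler forms $(1-s)\varpi+s\,dd^c\psi$, $0\le s\le1$, all dominate $\varpi$. So the Moser vector field associated with $d^c\psi-\lambda$ has length $O(r)$. It is complete, and its flow identifies $(W,\varpi)$ with $(W,dd^c\psi)$, fixing $\Delta$.

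The Liouville field of $d^c\psi$ is a positive multiple of the gradient of $\psi$ for the K\"ahler metric $dd^c\psi$, and $\psi$ has no critical points outside $\Delta$. Thus the sublevel sets of $\psi$ are Liouville domains. The backward Liouville flow moves any one of them into a Weinstein neighborhood of $\Delta$, multiplying the symplectic form by a constant. A dilation of the fibers of $T^*X$ removes this constant. The resulting embedding is exact because the domain retracts onto $\Delta$.
\end{proof}

We use Floer homology with $\mathbb Z/2$ coefficients and the gradings of \cite{Se}. For a closed exact graded Lagrangian $L\subset W$, let $HF_*(L)$ be the Floer homology of the pair formed by $L$ and $\Delta$. The differential lowers the action. We normalize so that a small graph of $dh$ has generators of action $h$ and of degree equal to the Morse index of $h$. The Floer theory of closed exact Lagrangians in a Liouville domain does not change under exact embeddings of the domain into other Liouville domains \cite[Lemma 7.2]{AS}. In particular it is preserved by exact symplectomorphisms of $W$.

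\begin{theorem}[\cite{FSS}, \cite{Na}, \cite{Ab}, \cite{Kr}]\label{nearby}
Let $L$ be a closed connected exact Lagrangian submanifold of the cotangent bundle of a closed connected manifold. Then the Maslov class of $L$ vanishes, and $L$ is isomorphic to a shift of the zero section in the Fukaya category over $\mathbb Z/2$.
\end{theorem}

By Lemma \ref{embed} the same holds in $W$. So for graded $L$ there is an integer $d(L)$ such that
\begin{equation}\label{HF}
HF_*(L)\cong H_{*-d(L)}(X;\mathbb Z/2)
\end{equation}
as modules over $H^*(\Delta;\mathbb Z/2)$. In particular, capping with a point of $\Delta$ is nonzero on the top degree.

We next choose a symplectic connection on the family. Take $N$ with $K_{Y/B}+NF$ ample, and let $\omega_Y$ be a normalized Fubini--Study form in this class. Take a smooth form $\theta\in c_1(-G)$ such that $\Omega_0=\pi^*\omega_Y+\varepsilon\theta$ is K\"ahler for all small $\varepsilon>0$. Let $s_j$ be the canonical section of $\mathcal O(E_j)$, and choose metrics for which $x_j=-\log|s_j|^2\ge1$. On $\cX^\circ$ put
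\begin{equation}\label{Omega}
\Omega=\Omega_0-\kappa\sum_j dd^c\log x_j
=\Big(\Omega_0-\kappa\sum_j\frac{dd^cx_j}{x_j}\Big)+\kappa\sum_j\frac{dx_j\wedge d^cx_j}{x_j^2}.
\end{equation}
The forms $dd^cx_j$ extend smoothly to $\cX$. We take $0<\kappa\le\varepsilon$ so small that the bracket dominates $\Omega_0/2$. Then $\Omega$ is K\"ahler, and its class on $\cX^\circ$ is $c_1(K_{\cX/B})$.

From now on $\omega=\Omega|_X$. Parallel transport in $\widetilde\cX$ along a based loop $\gamma$ in $B^\circ$ is a symplectomorphism $\phi_\gamma$ of $\tX$ commuting with $\Gamma$. So $\mathrm{id}\times\phi_\gamma$ descends to a symplectomorphism $\Phi_\gamma$ of $W$, and $L_\gamma=\Phi_\gamma(\Delta)$ is a closed Lagrangian submanifold.

\begin{lemma}\label{exact}
Each $L_\gamma$ is exact and has vanishing Maslov class. The line bundle $K_{\cX/B}\otimes q^*K_X^{-1}$ is topologically trivial on $\cX^\circ$.
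\end{lemma}

\begin{proof}
The inclusion $L_\gamma\subset W$ is a homotopy equivalence. After embedding in $T^*X$, translation by a closed one-form therefore makes $L_\gamma$ exact. By Theorem \ref{nearby} its Maslov class vanishes.

Let $c$ be a loop in $X$. Transport it along $\gamma$, and close the resulting cylinder by the homotopy in $X$ obtained from the geodesics joining $x$ to $\phi_\gamma(x)$. We get a torus $T$, which corresponds to $c\times\gamma$ under \eqref{prod}. The connection preserves $\Omega$, and the transported cylinder has area zero. Hence, up to sign, the Maslov index of the loop in $L_\gamma$ over $c$ is $2c_1(K_{\cX/B})\cdot T$, and the period of the Liouville form on it is $\int_T\Omega=c_1(K_{\cX/B})\cdot T$. Both therefore vanish, so $L_\gamma$ is exact.

Finally,
\[
H^2(\cX^\circ;\mathbb Z)=H^2(X;\mathbb Z)\oplus\big(H^1(X;\mathbb Z)\otimes H^1(B^\circ;\mathbb Z)\big).
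\]
The class $c_1(K_{\cX/B})-\alpha$ vanishes on $X$ and on all the tori $T$, so it is zero.
\end{proof}

Fix a nowhere zero continuous section $\sigma$ of this line bundle on $\cX^\circ$, and let $k_j\in\mathbb Z$ be its winding number about $E_j$. With $a_j=k_j-e_j$, we have in $H^2(\cX;\mathbb R)$
\begin{equation}\label{classes}
K_{\cX/B}=\alpha+\sum k_jE_j,\qquad\pi^*K_{Y/B}=\alpha+\sum a_jE_j .
\end{equation}
Since $K_X$ is topologically trivial on $\tX$, the section $\sigma$ gives a trivialization of the relative canonical bundle of $\widetilde\cX$ over $B^\circ$. This grades the maps $\phi_\gamma$, compatibly with composition. As the Maslov classes vanish, these gradings descend to $\Phi_\gamma$ and $L_\gamma$.

\begin{lemma}\label{hom}
The map $\gamma\mapsto d(L_\gamma)$ is a homomorphism $\pi_1(B^\circ)\to\mathbb Z$.
\end{lemma}

\begin{proof}
A homotopy of loops gives an isotopy of exact graded Lagrangians, so the map is well defined. The Lagrangian $L_{\gamma'}$ is isomorphic to $\Delta$ shifted by $d(L_{\gamma'})$. Applying the exact graded symplectomorphism $\Phi_\gamma$, we see that $\Phi_\gamma\Phi_{\gamma'}(\Delta)$ is isomorphic to $L_\gamma$ shifted by $d(L_{\gamma'})$.
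\end{proof}

\section{Monodromy near a singular fiber}\label{s4}

Fix $b\in P$ and a coordinate $t$ centered at $b$. In this section $E_j$ runs over the components of the fiber over $b$. Let $m_b$ be the minimum of $a_j$ over those components which are not $\pi$-exceptional.

\begin{lemma}\label{min}
We have $k_j\ge a_j\ge m_b$ for all $j$, and $\min_jk_j=m_b$. If $a_j=m_b$ for all nonexceptional $E_j$, then $a_j=m_b$ for all $j$.
\end{lemma}

\begin{proof}
By \eqref{classes} and the remark after \eqref{alpha}, the divisor $\sum(a_j-m_b)E_j$ is numerically trivial over $Y$. Its push-forward is effective. By the negativity lemma \cite[Lemma 3.39]{KM} it is effective, and it is zero if its push-forward is zero. The remaining assertions follow from \eqref{disc}.
\end{proof}

Let $\gamma_b$ be the positively oriented circle $-\log|t|^2=\ell$, joined to the base point by a path. Transport along this path allows us to regard the monodromy as a map of a fiber $X_t$ over the circle. It is the time $2\pi$ map of the horizontal lift $V$ of $\partial/\partial(\arg t)$. We keep $\Omega$ fixed and let $\ell\to\infty$.

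\begin{lemma}\label{noorbit}
The singular locus of the fiber over $b$ has a neighborhood which, for large $\ell$, meets no orbit of $V$ of period $2\pi$.
\end{lemma}

\begin{proof}
By compactness it suffices to work near one singular point. Choose coordinates $(w_1,\dots,w_p,y)$ with $t=w_1\cdots w_p$, where $p\ge2$ and $E_j=\{w_j=0\}$. The forms $\eta_j=\partial x_j$ differ from $-d\log w_j$ by smooth forms. By \eqref{Omega}, for a constant $\kappa'>0$, the metric is
\[
\kappa'\sum_{j\le p}x_j^{-2}|\eta_j|^2+H,
\]
where $H$ is uniformly equivalent to the Euclidean metric.

Let $(\xi_j,\nu_a)$ be the frame dual to $(\eta_j,dy_a)$. The Euclidean length of $\xi_j$ is $O(|w_j|)$, and the $\nu_a$ are bounded and uniformly independent. Put $\delta_j=x_j|w_j|$. In the frame $(x_j\xi_j/\sqrt{\kappa'},\nu_a)$, the matrix of the metric has blocks
\[
\delta_{jk}+O(\delta_j\delta_k),\qquad O(\delta_j),
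\]
and a bounded, uniformly positive definite block in the $\nu_a$. By the Schur complement formula its inverse has the same form. A smooth one-form has components $O(\delta_j)$ and $O(1)$ in this frame. Since $x_j\delta_j$ is bounded, we obtain
\begin{equation}\label{cometric}
\langle d\log w_j,d\log w_k\rangle=\frac{x_j^2}{\kappa'}\,\delta_{jk}+O(1).
\end{equation}

The field $V$ is orthogonal to the fibers and $d\log t\,(V)=\sqrt{-1}$. Therefore, in a small enough chart,
\[
d\arg w_j\,(V)=\frac{\operatorname{Re}\langle d\log w_j,d\log t\rangle}{|d\log t|^2}>0\qquad(1\le j\le p).
\]
Moreover $|V|$ is a constant multiple of $|d\log t|^{-1}$, which tends to zero with $t$. So an orbit starting in a smaller chart stays in the chart for time $2\pi$. If it closed up, the winding numbers of $w_1,\dots,w_p$ would be positive integers with sum one. This contradicts $p\ge2$.
\end{proof}

Since $f$ is a submersion along $E_j^\circ$, compact parts of $E_j^\circ$ may be identified smoothly with parts of $X_t$ for small $t$. Put $A_j=a_j-\varepsilon g_j$.

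\begin{lemma}\label{model}
For large $\ell$, the graph $L_{\gamma_b}$ is Hamiltonian isotopic to the graph $L$ of a symplectomorphism with the following properties.
\begin{enumerate}[(i)]
\item $L\cap\Delta$ is a disjoint union of nonempty compact submanifolds $N_j$ of real dimension $2n$, possibly with boundary. We may require $N_j$ to contain a given compact subset of $E_j^\circ$.
\item Near $N_j$, the Lagrangian $L$ is the graph of $dh_j$. The function $h_j$ is constant on $N_j$, and is smaller and has no critical points outside $N_j$.
\item Up to a common constant, the action of $N_j$ is $A_j+o(1)$.
\item After a Morse perturbation of $h_j$, a critical point of index $i$ has degree $i-2k_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $E_j^\circ$ write $x_j=\ell+\varphi_j$. Then $\varphi_j+\sum_{k\ne j}x_k$ is smooth on $E_j$. So $\varphi_j\to-\infty$ at the boundary of $E_j^\circ$, and its critical set is compact. In coordinates $(t,y)$ near a point of $E_j^\circ$, the form $\Omega$ has a potential
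\[
u(y)-\kappa\log\big(\ell+\varphi_j(y)\big)+O(|t|).
\]
The error estimate persists under differentiation in $\log t$ and $y$. In particular the forms on the fibers converge locally smoothly to a K\"ahler form on $E_j^\circ$. The disc $D_y$ on which $y$ is constant, bounded by our circle, has area
\begin{equation}\label{area}
\mu(y)=\frac{\kappa}{\ell+\varphi_j(y)}+O(|t|)=\frac\kappa\ell-\frac{\kappa\varphi_j(y)}{\ell^2}+O(\ell^{-3}).
\end{equation}
Up to $O(|t|)$, the potential is rotation invariant, and the vertical part of $V$ is the Hamiltonian field of the moment map, which is proportional to $\mu$.

We order the pair $L,\Delta$ so that a strip from $x$ to $x'$ unfolds to a cylinder $Z$ over the circle with $\partial Z=o_{x'}-o_x$, where $o_x$ is the orbit of $x$. The area of the strip is then $\int_Z\Omega$. By Stokes' theorem, the action of $\partial D_y$ is $-\mu(y)$ plus a constant. The lift $\phi_{\gamma_b}$ is the one close to the identity here, because $\rho$ kills the meridian. Hence, over any fixed compact part of $E_j^\circ$, the exact Lagrangian $L_{\gamma_b}$ is the graph of $dh$ in a Weinstein neighborhood of $\Delta$, and
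\[
\ell^2(h-\mathrm{const})\longrightarrow\kappa\varphi_j\quad\text{in }C^\infty .
\]
By Lemma \ref{noorbit}, sufficiently large compact parts contain all the intersection points.

Choose $c_0<c_1$ below all critical values of $\kappa\varphi_j$, and below its values on the given compact set. Let $\chi$ be smooth, with $\chi(s)=s$ for $s\le c_0$, $\chi'>0$ for $s<c_1$, and $\chi$ constant for $s\ge c_1$. Replace $\ell^2(h-\mathrm{const})$ by its composition with $\chi$. This changes $h$ by $O(\ell^{-2})$ in $C^2$, and gives (i) and (ii).

Now let $x$ and $x'$ be intersection points near $E_i^\circ$ and $E_j^\circ$. Cap their orbits by small discs $D,D'$ transverse to these divisors. The sphere $S=D+Z-D'$ has $\alpha\cdot S=F\cdot S=0$, since $X$ is aspherical and $S$ lies over a disc. Its intersection numbers with the components are those of $D-D'$. The potentials $\log x_k$ contribute no residues, so \eqref{classes} gives
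\[
\int_S\Omega=A_i-A_j,\qquad c_1(K_{\cX/B})\cdot S=k_i-k_j .
\]
The first equation and \eqref{area} give (iii). In the frames which extend over $D$ and $D'$, the linearized flows stay close to the identity, so the local indices are Morse indices. The index of the strip is the difference of these Morse indices plus $-2c_1(K_{\cX/B})\cdot S$. Correspondingly, passing to the trivialization $\sigma$, of winding number $k_j$, shifts the local degree by $-2k_j$. This is (iv).
\end{proof}

\begin{proposition}\label{shift}
We have $d(L_{\gamma_b})=-2m_b$.
\end{proposition}

\begin{proof}
Perturb the $h_j$ to Morse functions by a very small amount, and filter the Floer complex by action. By Gromov compactness, strips of very small area stay near a single $N_j$. They compute its local Floer homology, which is unchanged when $h_j$ is scaled down. It therefore equals the local Morse homology of $h_j$ (\cite{Fl}; see also \cite{McL}). By Lemma \ref{model}(ii) this is $H_*(N_j,\partial N_j;\mathbb Z/2)$. We obtain a spectral sequence converging to $HF_*(L)$, whose first page in degree $s$ is
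\[
\bigoplus_j H_{s+2k_j}(N_j,\partial N_j;\mathbb Z/2),
\]
and whose differentials strictly lower the action.

By Lemma \ref{min}, the highest degree on this page is $2n-2m_b$. Among the $N_j$ with $k_j=m_b$ choose one of least action. Its fundamental class has degree $2n-2m_b$, so it is not hit by any differential. Degree $2n-2m_b-1$ occurs only for components with $k_j=m_b$, and none of these has smaller action. So all differentials vanish on this class. Thus the top degree of $HF_*(L)$ is $2n-2m_b$, and \eqref{HF} completes the proof.
\end{proof}

\begin{proposition}\label{const}
We have $a_j=m_b$ for every $j$.
\end{proposition}

\begin{proof}
Otherwise, by Lemma \ref{min}, there is a nonexceptional component $E_1$ with $k_1=a_1>m_b$. The form $\pi^*\omega_Y$ is K\"ahler near a general point of $E_1$, and there $\Omega|_{E_1}$ converges smoothly to its restriction as $\varepsilon\to0$. Hence, for all small $\varepsilon$ and then all large $\ell$, we may arrange that $N_1$ contains a Darboux ball $U$ whose radius is independent of $\varepsilon$ and $\ell$.

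Inside $U\times U\subset W$, the Lagrangian $L$ coincides with $\Delta$. Identify $\mathbb C^n\times\overline{\mathbb C^n}$ linearly with $T^*\mathbb C^n$. Fix a small function $\beta\ge0$ with compact support in $U$, and a point $p\in U$ with $d\beta(p)\ne0$. Replace $L\cap(U\times U)$ by the graph of $d\beta$, and then make a very small Morse perturbation. The result $L'$ is Hamiltonian isotopic to $L$. It misses a ball about $(p,p)$ whose radius is independent of $\varepsilon$ and $\ell$. We choose the almost complex structure to be standard on this ball.

Put $C=\max|g_j|$. By Lemmas \ref{min} and \ref{model}, and since $\beta\geq0$, every generator for $L'$ has action at least $m_b-C\varepsilon-o(1)$. The generators over $N_1$ have degree at most $2n-2k_1<2n-2m_b$. Thus a generator of degree $2n-2m_b$ belongs to a component with $k_j=a_j=m_b$, and its action is at most $m_b+C\varepsilon+o(1)$.

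By \eqref{HF} and Proposition \ref{shift}, capping with a point of $\Delta$ is nonzero in degree $2n-2m_b$. This operation counts holomorphic strips whose boundary passes through the point. So for a generic point of $\Delta$ close to $(p,p)$ there is a strip through it, starting at a generator of degree $2n-2m_b$. Its area is at most $2C\varepsilon+o(1)$.

On the other hand, inside the above ball this strip has boundary only on the linear Lagrangian $\Delta$, and its ends lie outside the ball. The monotonicity inequality bounds its area below by a positive constant independent of $\varepsilon$ and $\ell$. Taking $\varepsilon$ small and then $\ell$ large gives a contradiction.
\end{proof}

\section{Rigidity theorems}\label{s5}

\begin{theorem}\label{iso}
Let $X$ be a compact K\"ahler manifold with nonpositive sectional curvature and ample canonical bundle. Every family through $X$ with finite outer monodromy is isotrivial.
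\end{theorem}

\begin{proof}
Make the reductions of \S\ref{s1}. The loops $\gamma_b$, $b\in P$, add up to zero in $H_1(B^\circ;\mathbb Z)$. By Lemma \ref{hom} and Proposition \ref{shift}, we have $\sum_b m_b=0$. Proposition \ref{const} and \eqref{classes} now give
\[
\pi^*K_{Y/B}=\alpha+\Big(\sum_{b\in P}m_b\Big)F=\alpha\quad\text{in }H^2(\cX;\mathbb R).
\]
Hence $K_{Y/B}^{n+1}=\alpha^{n+1}=0$ by \eqref{alpha}. By Proposition \ref{positive} the family is isotrivial.
\end{proof}

\begin{corollary}\label{finiteout}
Let $X$ be as in Theorem \ref{iso}, and suppose that $\Out(\pi_1(X))$ is finite. Then $X$ is an isolated point of the moduli space of canonically polarized manifolds. All small deformations of $X$ are biholomorphic to $X$, and $X$ can be defined over a number field.
\end{corollary}

\begin{proof}
For large $l$, the $l$-canonically embedded manifolds with the Hilbert polynomial of $X$ are parametrized by a scheme of finite type over $\mathbb Q$, whose quotient by the projective group is the moduli space \cite{Vi}. Let $\mathcal H$ be the connected component of its set of complex points which contains $X$. Any point of $\mathcal H$ is joined to $X$ by a chain of irreducible algebraic curves. Applying Theorem \ref{iso} successively to their normalizations, we find that every point of $\mathcal H$ represents $X$. This proves the first assertion.

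Ampleness of the canonical bundle is an open condition. So the fibers of a small deformation of $X$ are represented by points of $\mathcal H$. Finally, $\mathcal H$ has a point over $\overline{\mathbb Q}$.
\end{proof}

\begin{theorem}\label{rigid}
Let $X$ be a compact K\"ahler manifold of dimension $n\ge2$ with negative sectional curvature. Let $\mathcal Y\to S$ be a smooth proper holomorphic family over a connected base, with $\mathcal Y_{s_0}\cong X$.
\begin{enumerate}[(1)]
\item We have $\mathcal Y_s\cong X$ for all $s$ near $s_0$.
\item If all the fibers are K\"ahler, then $\mathcal Y_s\cong X$ for all $s\in S$.
\end{enumerate}
Moreover, $X$ can be defined over a number field.
\end{theorem}

\begin{proof}
The Ricci curvature of $X$ is negative, so $K_X$ is ample. The fundamental group of a closed negatively curved manifold of real dimension at least three has finite outer automorphism group (\cite[5.4.A]{Gr}; see also \cite{BF}). Thus Corollary \ref{finiteout} gives (1) and the last assertion.

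In case (2), each fiber is a compact K\"ahler manifold homotopy equivalent to $X$, so its canonical bundle is ample \cite{CY}. The family then defines a continuous map from $S$ to the moduli space. Its image is connected and contains the isolated point $X$, so it consists of this point.
\end{proof}

\begin{remark}
The hypothesis on $\Out(\pi_1(X))$ in Corollary \ref{finiteout} cannot be dropped, as hyperbolic curves and their products show.
\end{remark}

Two questions are left open by this method. Theorem \ref{rigid} says that the Kuranishi space of $X$ is supported at one point, but it does not give $H^1(X,T_X)=0$. It also gives no comparison between $X$ and a homotopy equivalent K\"ahler manifold which is not known to be a deformation of $X$ or of its conjugate.

\end{document}
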